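\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Beta}{\mathrm{Beta}}
\renewcommand{\Re}{\mathop{\rm Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[The norm of Knapp-Stein operators]{On the norm of Knapp-Stein operators for the degenerate principal series of complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a sharp Hardy-Littlewood-Sobolev inequality on every flag manifold $G/P$ of a complex simple Lie group. For all real $q\geq 3h+13$, where $h$ is the Coxeter number, the Knapp-Stein operator from $L^{q/(q-1)}$ to $L^q$ attains its norm on the spherical vector, and this norm is an explicit product over roots. For parabolic subgroups of Heisenberg type, the result covers the whole half-line of exponents on which the Knapp-Stein integral converges, except for an interval of length at most $20$. The proof combines a symmetrisation on random graphs with an exact partition of the Knapp-Stein kernel, which removes all arithmetic conditions on $q$.
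\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background and purpose}

Clare \cite{Clare} realised the Knapp-Stein operators of a degenerate principal series of the complex symplectic group as Fourier transforms, and determined their $K$-spectrum. Similar spectral results hold for the $\mathrm{Cos}^\lambda$ transforms on Grassmannians \cite{OP}. On the unitary axis, the normalised operators are isometries of $L^2$. At the real parameters considered here, the invariant norms are $L^p$-norms, and the spectrum no longer gives the norm of the operator.

Computing that norm is a classical problem. For the Lorentz groups, the answer is Lieb's sharp Hardy-Littlewood-Sobolev inequality \cite{Lieb}: the spherical vector is extremal. Frank and Lieb \cite{FL} proved the same for $\mathrm{SU}(n,1)$, and Christ, Liu and Zhang \cite{CLZ} for $\mathrm{Sp}(n,1)$ in a range of exponents. \O rsted \cite[Appendix]{Orsted} conjectured that this property extends to other groups, at suitable real parameters. In higher rank, the closest results known to us concern projective spaces. Adamczak, Paouris, Pivovarov and Simanjuntak \cite[Theorem 2.3]{APPS} treat the real projective space when the target exponent $q$ is an integer; see \cite{EH} for complex counterparts. Their method rests on rearrangements along lines in a vector space.

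This article deals with all parabolic subgroups $P$ of all complex simple groups $G$, at real exponents. Let $\rho_P$ be half the sum of the roots of the nilradical of $P$, and $\rho$ half the sum of the positive roots. We prove that the Knapp-Stein operator $T_{1/q}$ of $G/P$, defined in Section~\ref{setting}, satisfies
\begin{equation}\label{main}\tag{$\dag$}
\|T_{1/q}\|_{L^{q/(q-1)}\to L^q}=\prod_{\alpha>0}\frac{\langle\rho,\alpha^\vee\rangle}{\langle\rho-\frac2q\rho_P,\alpha^\vee\rangle}
\end{equation}
for every real $q\geq3h+13$, where $h$ is the Coxeter number of $G$. The integral defining $T_{1/q}$ converges exactly when $q$ exceeds an integer $\iota$, which is the Fano index of $G/P$ if $P$ is maximal. For the parabolic subgroups of Heisenberg type singled out in \cite{Clare}, we obtain \eqref{main} for every real $q\geq\iota+20$, whatever the rank. We expect \eqref{main} to hold for all $q>\iota$, but do not prove this.

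The argument compares the operator with spin systems on random graphs. The relation between such systems, the Bethe functional and operator norms is known for finite state spaces \cite{Vontobel,GSV}. Log-concave systems on trees were studied in \cite{LZ}, and the use of many-particle systems on Fano manifolds goes back to Berman \cite{Berman}. In our setting, the convexity theorems of Pr\'ekopa and Berndtsson force the optimal states to be $K$-invariant.

The difficulty is that $q$ plays the role of the valency of the graph, which has to be an integer. We overcome it by adding a radial variable and cutting the kernel into finitely many pieces. Each piece fits at a vertex of integral valency, and none of them loses anything on the spherical vector.

\subsection*{Outline}
Section~\ref{setting} introduces the operators and computes their value on the spherical vector. In Section~\ref{beta} we prove a sharp inequality in one variable and use it to construct the partition of the kernel, in Proposition~\ref{partition}. Section~\ref{graphs} contains the symmetrisation argument, which leads to the entropy inequality of Proposition~\ref{symm}. The two are combined in Section~\ref{norm}: Theorem~\ref{criterion} proves \eqref{main} under a numerical condition on $q$, and Theorem~\ref{ranges} gives the ranges announced above.

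\section{Setting and notations}\label{setting}

\subsection{Complex flag manifolds}

Let $G$ be a simply connected complex simple Lie group, $K$ a maximal compact subgroup and $P$ a proper parabolic subgroup. The flag manifold $X=G/P$ has complex dimension $n$ and carries a $K$-invariant probability measure $\sigma$.

Let $V$ be the irreducible holomorphic representation of highest weight $2\rho_P$, with a $K$-invariant Hermitian product. The orbit of the highest weight line is the anticanonical embedding $X\subset\mathbb{P}(V)$. If $\hat x$ denotes a unit vector on the line $x$, we set
\[\Delta(x,x')=|\langle\hat x,\hat x'\rangle|^2,\qquad W=\log\Delta,\qquad W_\eps=\log(\Delta+\eps)\quad(\eps>0).\]
Let $\beta_1\leq\dots\leq\beta_n$ be the numbers $\langle\rho,\alpha^\vee\rangle/\langle2\rho_P,\alpha^\vee\rangle$, where $\alpha$ runs over the roots of the nilradical, and let $\iota=1/\beta_1$. The minimum is attained at a simple root, so $\iota$ is an integer, at least equal to $2$.

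\subsection{Degenerate principal series and Knapp-Stein operators}

The Jacobian of $g\in G$ with respect to $\sigma$ is $|g\hat x|^{-2}$. The degenerate principal series representation
\[\Pi_t(g)f(x)=|g^{-1}\hat x|^{-2t}f(g^{-1}x)\]
is therefore isometric on $L^{1/t}(X,\sigma)$ for $0<t<1$. Throughout, we write
\[\theta=1/q,\qquad p=q/(q-1).\]

\begin{definition}
The \emph{Knapp-Stein operator} with parameter $\theta$ is
\[T_\theta f(x')=\int_X\Delta(x,x')^{-\theta}f(x)\,d\sigma(x).\]
\end{definition}

A change of variables gives $T_\theta\,\Pi_{1-\theta}(g)=\Pi_\theta((g^*)^{-1})\,T_\theta$. This is the standard intertwining operator from $P$ to the opposite parabolic subgroup, in the compact picture.

\begin{remark}
For $G=\mathrm{Sp}(d,\C)$ and $X=\mathbb{P}^{2d-1}$, an isometry in the second variable turns $\Delta^{-\theta}$ into a power of the modulus of the symplectic form. Then $T_\theta$ is a multiple of the spherical intertwiner of \cite{Clare}, that is, of the symplectic Fourier transform on functions homogeneous of degree $-4d/p$.
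\end{remark}

\begin{lemma}\label{cfunction}
For fixed $x'$, the law of $-W(\cdot,x')$ under $\sigma$ is that of a sum of independent exponential variables with rates $\beta_1,\dots,\beta_n$. In particular, $\Delta^{-z}$ is integrable exactly when $\Re z<1/\iota$, and then
\[c(z):=\int_X\Delta(x,x')^{-z}\,d\sigma(x)=\prod_{j=1}^n\frac{\beta_j}{\beta_j-z}.\]
\end{lemma}

\begin{proof}
For an integer $l\geq0$, the function $\Delta^l$ is the squared modulus of a coefficient of the representation of $K$ with highest weight $2l\rho_P$. By Schur orthogonality and the Weyl dimension formula, its integral is $\prod_j\beta_j/(\beta_j+l)$. A law on $[0,1]$ is determined by its moments.
\end{proof}

The right-hand side of \eqref{main} is thus $c(\theta)=T_\theta1$. We write $\E F(W)$ for $\int F(W(x,x'))\,d\sigma(x)$.

\subsection{Entropy}

For a probability measure $\nu$ and a positive measure $\lambda$, let $H(\nu|\lambda)=\int\log\frac{d\nu}{d\lambda}\,d\nu$, with value $+\infty$ if there is no density. If $\pi$ is a probability measure on a product, with marginals $\nu$ and $\nu'$, and $\mathcal K$ is a positive kernel, we set
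\[I(\pi)=H(\pi|\nu\otimes\nu'),\qquad S_{\mathcal K}(\pi)=\int\log\mathcal K\,d\pi-I(\pi).\]
We use the lower semicontinuity of $H$, the data processing inequality, Pinsker's inequality and the formulas
\begin{gather}
\int\log F\,d\nu-H(\nu|\lambda)\leq\log\int F\,d\lambda,\label{gibbs}\\
I(\pi)=H(\pi|\lambda\otimes\lambda')-H(\nu|\lambda)-H(\nu'|\lambda').\label{chain}
\end{gather}

\section{Beta integrals and a partition of the kernel}\label{beta}

\subsection{A sharp inequality in one variable}

We denote by $\Beta(a,b)$ the law with density $x^{a-1}(1-x)^{b-1}/B(a,b)$ on $[0,1]$. The following lemma is a fractional version of the inequality of Bliss \cite{Bliss}. Its proof uses two classical devices, power iteration and sliding.

\begin{lemma}\label{bliss}
Let $j,l,S$ be real numbers with $j>0$ and $j+1<l<S$. Let $Rf(y)=\E f(yU)$, where $U$ has law $\Beta(j,l-j)$. Then
\[\|Rf\|_{L^{S/j}(\Beta(l,S-l))}\leq\|f\|_{L^{S/l}(\Beta(j,S-j))}.\]
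\end{lemma}

\begin{proof}
The operator $R$ is the conditional expectation given $y$ for the Dirichlet law, proportional to
\begin{equation}\label{dirichlet}
x^{j-1}(y-x)^{l-j-1}(1-y)^{S-l-1}\,dx\,dy,\qquad0<x<y<1.
\end{equation}
Its adjoint is $R^*g(x)=\E g(x+(1-x)U')$, with $U'$ of law $\Beta(l-j,S-l)$. Let $Q(f)$ be the ratio of the two norms in the statement. For $f$ positive and continuous, set
\[\mathcal Nf=\left(R^*\big((Rf)^{(S-j)/j}\big)\right)^{l/(S-l)}.\]
Two applications of H\"older's inequality give $Q(\mathcal Nf)\geq Q(f)$, with equality only if $\mathcal Nf$ is proportional to $f$.

For $\lambda>0$, let $d_\lambda(x)=1-x+\lambda x$ and $D_\lambda^af(x)=d_\lambda(x)^{-a}f(\lambda x/d_\lambda(x))$. For each $a$, this is an action of the multiplicative group. Changing variables yields
\[RD^l_\lambda=D^j_\lambda R,\qquad R^*D^{S-j}_\lambda=\lambda^{j-l}D^{S-l}_\lambda R^*,\qquad Q(D^l_\lambda f)=Q(f).\]
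Hence $\mathcal N$ commutes with $D^l_\lambda$ up to a scalar. Moreover $R$ and $R^*$ preserve non-decreasing functions, and non-increasing ones. Thus, if $d_\lambda^lf$ is monotone, so is $d_\lambda^jRf$; and if $d_\lambda^jRf$ is monotone, so is $d_\lambda^l\mathcal Nf$, always in the same direction.

Let $\mathcal C(\lambda_1,\lambda_2)$ be the set of positive functions $f$ with $f(0)=1$ such that $d_{\lambda_1}^lf$ is non-increasing and $d_{\lambda_2}^lf$ is non-decreasing. Their logarithms are uniformly Lipschitz, so this set is compact in $C[0,1]$. It is stable under $f\mapsto\mathcal Nf/\mathcal Nf(0)$.

We claim that $\mathcal Nf/\mathcal Nf(0)$ lies in such a set whenever $f$ is a positive polynomial. Since $l-j>1$, the function
\[y^jRf(y)=C\int_0^yx^{j-1}(1-x/y)^{l-j-1}f(x)\,dx\]
has a positive derivative on $(0,1]$. Therefore $j+y(\log Rf)'>0$ on $[0,1]$, and $d_\lambda^jRf$ is non-decreasing for large $\lambda$. The reflection $x\mapsto1-x$ turns $R^*$ into an operator of the same type as $R$. So, for $g$ smooth and positive, $d_\lambda^{S-l}R^*g$ is non-increasing for small $\lambda$. This proves the claim. By density, it now suffices to show that $Q\leq1$ on each $\mathcal C(\lambda_1,\lambda_2)$.

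Let $f$ maximise $Q$ on this set, so that $\mathcal Nf$ is proportional to $f$. There is a least $\lambda>0$ for which $d_\lambda^lf$ is non-decreasing, since any such $\lambda$ is at least $\lambda_1$. Replacing $f$ by $D^l_{1/\lambda}f$, we may assume that the least value is $1$.

Suppose that $f$ is not constant. Then
\[(Rf)'(y)=Cy^{-l}\int_0^yx^j(y-x)^{l-j-1}f'(x)\,dx\]
has a positive lower bound near $y=1$, and so does the derivative of $g=(Rf)^{(S-j)/j}$. Since $x+(1-x)U'\geq U'$, the function
\[(R^*g)'(x)=\E\big[(1-U')\,g'(x+(1-x)U')\big]\]
has a positive lower bound on $[0,1)$. So does $f'$. Hence $d_\lambda^lf$ is non-decreasing for some $\lambda<1$, a contradiction. Thus $f$ is constant and $Q(f)=1$.
\end{proof}

\begin{lemma}\label{convolution}
Let $N>0$ and $a,b>N+1$. Write $a+b=kN$ and $k'=k/(k-1)$, and let $\varrho(s)=e^{as}(1+e^s)^{-kN}/B(a,b)$. There is a continuous function $L\geq0$ on $\R$ such that, for $F,F'\geq0$,
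\begin{gather}
\iint L(s+s')F(s)F'(s')\,ds\,ds'\leq\|F\|_{k'}\|F'\|_{k'},\label{L1}\\
\int L(s+s')\varrho(s')^{1/k'}\,ds'=\varrho(s)^{1/k},\label{L2}\\
\int L(s)e^{\zeta s}\,ds=C\,B\!\left(\tfrac ak+\zeta,\,b-N\right)B\!\left(\tfrac bk-\zeta,\,a-N\right),\label{L3}
\end{gather}
where $C>0$ and $-a/k<\Re\zeta<b/k$.
\end{lemma}

\begin{proof}
Take $S=kN$ and $l=S-N$, so that $l-a=b-N$ and $l-b=a-N$. Let $(x,y)$ and $(x',y)$ have the laws \eqref{dirichlet} with $j=a$ and $j=b$, the variables $x$ and $x'$ being independent given $y$. As $a/S+b/S=1$, H\"older's inequality and Lemma~\ref{bliss} give
\begin{equation}\label{hyper}\E f(x)g(x')\leq\|f(x)\|_{k'}\|g(x')\|_{k'}.\end{equation}
Use the coordinates $e^s=x/(1-x)$, $e^{-s'}=x'/(1-x')$ and $e^t=y/(1-y)$. Both $s$ and $s'$ have density $\varrho$, and the density of $(s,t,s')$ is a multiple of
\[\varrho(s)^{1/k'}e_a(t-s)\,e_b(t+s')\,\varrho(s')^{1/k'},\qquad e_j(t)=e^{-jt/k}(1-e^{-t})_+^{\,l-j-1}.\]
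So $(s,s')$ has density $\varrho(s)^{1/k'}L(s+s')\varrho(s')^{1/k'}$, where $L(s)$ is a multiple of $\int e_a(t)e_b(t+s)\,dt$. Now \eqref{L1} is \eqref{hyper}, formula \eqref{L2} expresses the first marginal, and \eqref{L3} is Euler's integral.
\end{proof}

\subsection{Partition of the Knapp-Stein kernel}

\begin{definition}\label{admissible}
A real number $q$ is \emph{admissible} for $X$ if there are positive integers $k$ and $N$ such that
\begin{enumerate}
\item[(A1)] $k\geq N+3$ and $(k-1)(N-2)\geq n+N$;
\item[(A2)] $q\geq k+4N-1$;
\item[(A3)] $q(k-1)\beta_j\geq k+N+j-2$ for $1\leq j\leq n$.
\end{enumerate}
\end{definition}

Condition (A3) implies $q>\iota$. Fix such $q$, $k$ and $N$, and let $A$ be the number in $(N-2,N-1]$ for which $q-A$ is an integer. The following parameters are used until the end of the article.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\begin{center}\textsc{Parameters of the pieces} ($0\leq i\leq N$)\end{center}
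\begin{gather*}
\gamma=\frac{\theta}{k-1},\qquad m_i=q-k-A+i,\qquad\theta_i=\frac{1-m_i\theta}{k},\\
a_i=(k-1)A+i,\qquad b_i=kN-a_i,\qquad d\m_i(u)=e^{k\theta_iu}\,du,\\
\omega_i=\binom Ni\frac{B(a_i,b_i)}{B(a_0,b_N)}.
\end{gather*}
\end{minipage}}
\medskip

The $m_i$ are integers. By (A1) and (A2),
\begin{equation}\label{bounds}
m_i\geq3N,\qquad a_i>n+N,\qquad b_i\geq N+2,
\end{equation}
and direct substitution gives
\begin{equation}\label{slope}
\theta_i=\theta-\gamma i+\gamma a_i/k>0.
\end{equation}
Let $\varrho_i$ and $L_i$ be given by Lemma~\ref{convolution} for $(a_i,b_i)$. Define the probability density $r_i$ with respect to $\m_i$ by $r_i\,d\m_i=\gamma\varrho_i(\gamma s)\,ds$, and let $F_i=r_i^{1/k'}$.

\begin{proposition}\label{partition}
There are continuous non-increasing functions $\kappa_i:\R\to(0,\infty)$, with $\kappa_i(w)\leq Ce^{-\theta_iw}$, such that
\begin{equation}\label{radial}
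\iint\E\,\kappa_i(u+u'+W)\,F(u)F'(u')\,d\m_i\,d\m_i\leq\|F\|_{L^{k'}(\m_i)}\|F'\|_{L^{k'}(\m_i)}
\end{equation}
for all $F,F'\geq0$, and such that for every $w\in\R$,
\begin{equation}\label{unity}
\sum_{i=0}^N\omega_i\iint\kappa_i(s+s'+w)F_i(s)F_i(s')\,d\m_i\,d\m_i=\frac{e^{-\theta w}}{c(\theta)}.
\end{equation}
Moreover $\sum_i\omega_i=1$.
\end{proposition}

\begin{proof}
Let $M_i(w)=\gamma^{2/k}e^{-\theta_iw}L_i(\gamma w)$. We first construct $\kappa_i$ so that
\begin{equation}\label{deconv}\E\,\kappa_i(w+W)=M_i(w).\end{equation}
Inequality \eqref{radial} is then \eqref{L1}, rescaled by $\gamma$.

Put $z_0=\theta-\gamma i>0$ and $z_1=z_0+\gamma N$. Condition (A3) implies $\beta_j\geq z_1+(j-1)\gamma$. By \eqref{L3} and \eqref{slope}, the transform $\widehat M_i(z)=\int M_i(w)e^{zw}dw$ converges for $z_0<\Re z<z_1$. In this strip, $z\widehat M_i(z)/c(z)$ is a positive multiple of
\begin{multline*}
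\frac{z}{z-z_0}\;B\!\left(\frac{z-z_0}{\gamma}+1,\ b_i-N-1\right)\\
\times\prod_{j=1}^n\frac{\beta_j-z}{z_1+(j-1)\gamma-z}\;\times\;B\!\left(\frac{z_1-z}{\gamma}+n,\ a_i-N-n\right).
\end{multline*}
Each factor is the Laplace transform of a positive measure. For the Beta functions, this follows from \eqref{bounds} and Euler's integral. For the other factors, use
\[\frac z{z-z_0}=1+z_0\int_{-\infty}^0e^{(z-z_0)t}dt,\qquad\frac{\beta-z}{v-z}=1+(\beta-v)\int_0^\infty e^{(z-v)t}dt,\]
where $v\leq\beta$. Hence $z\widehat M_i(z)/c(z)=\int e^{zt}\,d\lambda(t)$ for an absolutely continuous positive measure $\lambda$, whose support is unbounded above.

Set $\kappa_i(w)=\lambda([w,\infty))$. This function is positive, continuous and non-increasing. It is $O(e^{-\theta_iw})$ because $z_0<\theta_i<z_1$. Its Laplace transform is $\widehat M_i/c$, which gives \eqref{deconv} almost everywhere. A monotone function that agrees almost everywhere with a continuous one agrees with it everywhere, so \eqref{deconv} holds for all $w$.

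Now write $y=e^{\gamma w}$. By \eqref{L2} and \eqref{slope},
\begin{align*}
\iint M_i(s+s'+w)&F_i(s)F_i(s')\,d\m_i\,d\m_i=e^{-\theta_iw}\int\varrho_i(s)^{1/k'}\varrho_i(s+\gamma w)^{1/k}\,ds\\
&=e^{-\theta w}\int_0^1\frac{y^i}{(1-x+xy)^N}\,\frac{x^{a_i-1}(1-x)^{b_i-1}}{B(a_i,b_i)}\,dx.
\end{align*}
Multiply by $\omega_i$ and sum over $i$. Since $a_i=a_0+i$ and $b_i=b_N+N-i$, the binomial theorem shows that the result is $e^{-\theta w}$. At $w=0$ this gives $\sum\omega_i=1$.

If $\Psi$ is the left-hand side of \eqref{unity}, we have proved that $\E\Psi(w+W)=e^{-\theta w}$. The right-hand side satisfies the same equation. Convolution with an exponential law is injective, being inverted by a first order differential operator. By Lemma~\ref{cfunction}, the two sides of \eqref{unity} agree almost everywhere, hence everywhere by monotonicity.
\end{proof}

\section{Symmetrisation on random graphs}\label{graphs}

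\subsection{The Bethe functional}

We need the classical first moment formula for random graphs (compare \cite{Vontobel,GSV}), with several kinds of vertices and edges. Let $Y$ be a compact metric space. Consider
\begin{itemize}
\item finitely many \emph{classes} $i$, each with a weight $\tau_i>0$ and two finite non-zero measures $\lambda_i,\lambda_i'$ on $Y$;
\item finitely many \emph{colours} $e$, each with a continuous kernel $\mathcal K_e>0$ on $Y\times Y$ and integers $d_{ei}\geq0$ such that $D_e=\sum_i\tau_id_{ei}>0$.
\end{itemize}
For a large integer $M$, take $\lfloor\tau_iM\rfloor$ left vertices and as many right vertices of class $i$, each with $d_{ei}$ half-edges of colour $e$. Match the left and right half-edges of each colour uniformly and independently. For the resulting bipartite multigraph $\Gamma$, let
\[Z_\Gamma=\int\prod_{\text{edges }(v,v')}\mathcal K_e(y_v,y_{v'})\prod_vd\lambda_i(y_v)\prod_{v'}d\lambda_i'(y_{v'}),\]
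where each factor is indexed by the relevant colour or class.

A \emph{state} is a family of probability measures $\nu_i,\nu_i'$ on $Y$ and $\pi_e$ on $Y\times Y$, such that the marginals of $\pi_e$ are $D_e^{-1}\sum_i\tau_id_{ei}\nu_i$ and $D_e^{-1}\sum_i\tau_id_{ei}\nu_i'$. The functional
\[\B=\sum_eD_eS_{\mathcal K_e}(\pi_e)-\sum_i\tau_i\big(H(\nu_i|\lambda_i)+H(\nu_i'|\lambda_i')\big)\]
is upper semicontinuous on the weakly compact set of states, so it attains its maximum.

\begin{lemma}\label{bethe}
One has $\displaystyle\lim_{M\to\infty}M^{-1}\log\E Z_\Gamma=\max\B$.
\end{lemma}

\begin{proof}
A uniform change of size $\delta$ in the $\log\mathcal K_e$ changes both sides by at most $\delta\sum D_e$. It is therefore enough to prove the formula, with a supremum, for kernels that are constant on products of cells of a finite Borel partition.

In that case $Y$ may be replaced by the set of cells. Indeed, projecting a state does not decrease $\B$, by data processing. Conversely, a state on the cells lifts with the same value. Inside each cell, take $\nu_i$ and $\nu_i'$ proportional to $\lambda_i$ and $\lambda_i'$. Given a pair of cells, take the two coordinates of $\pi_e$ independent, with the conditional laws prescribed by its marginals.

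Assume now that $Y$ is finite. By Stirling's formula, the configurations of left vertices of class $i$ with empirical law $\nu_i$ have mass $\exp(-M\tau_iH(\nu_i|\lambda_i)+o(M))$, and similarly on the right. Suppose that $n_y$ left and $n'_{y'}$ right half-edges of colour $e$ carry the values $y$ and $y'$. The probability of matching them with pair counts $n_{yy'}$ is
\[\frac{\prod n_y!\,\prod n'_{y'}!}{(\sum n_y)!\,\prod n_{yy'}!}=\exp\big(-MD_eI(\pi_e)+o(M)\big),\]
where $\pi_e$ is the law proportional to $n_{yy'}$. The number of possible counts is polynomial in $M$, and every state is a limit of normalised counts. The formula follows.
\end{proof}

\subsection{An entropy inequality}

We use two convexity theorems.
\begin{itemize}
\item Pr\'ekopa \cite{Prekopa}: if $F(u,s)$ is log-concave on $\R^a\times\R^b$, then $\int F(u,s)\,du$ is log-concave in $s$.
\item Berndtsson \cite[Theorem 1.1]{Berndtsson}: consider volume forms on a Fano manifold, written $e^{-\phi(t,z)}|dz|^2$ in holomorphic charts, with $t$ in a vertical strip of $\C$. If $\phi$ is plurisubharmonic in $(t,z)$ and independent of $\mathrm{Im}\,t$, then the total volume is log-concave in $\Re t$.
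\end{itemize}

With $\kappa_i$ as in Proposition~\ref{partition} and $\eps>0$, define kernels on $X\times\R$ and on $X$ by
\[\mathcal K_i\big((x,u),(x',u')\big)=\kappa_i\big(u+u'+W_\eps(x,x')\big),\qquad\mathcal K_*=e^{-\theta W_\eps}.\]

\begin{proposition}\label{symm}
Let $\tau_0,\dots,\tau_N>0$ and $\bar m=\sum\tau_im_i$. Let $\pi_i$ be probability measures on $(X\times\R)^2$, with marginals $\nu_i,\nu_i'$. Assume that
\begin{itemize}
\item $I(\pi_i)$ is finite and $\log\mathcal K_i$ is $\pi_i$-integrable;
\item $\nu_i$ and $\nu_i'$ have densities with respect to $\sigma\otimes\m_i$, whose logarithms are integrable for $\nu_i$ and $\nu_i'$ respectively;
\item the projections of $\nu_i$ and $\nu_i'$ to $X$ have bounded densities.
\end{itemize}
Let $\pi_*$ be a probability measure on $X^2$ whose marginals are the projections of $\bar m^{-1}\sum\tau_im_i\nu_i$ and $\bar m^{-1}\sum\tau_im_i\nu_i'$. Then
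\begin{multline}\label{entropy}
\sum_i\tau_i\Big(kS_{\mathcal K_i}(\pi_i)-H(\nu_i|\sigma\otimes\m_i)-H(\nu_i'|\sigma\otimes\m_i)\Big)\\+\bar m\,S_{\mathcal K_*}(\pi_*)\leq\bar m\log c(\theta).
\end{multline}
\end{proposition}

\begin{proof}
\emph{Reduction to a compact space.} Let $L\geq1$. Whenever $u>L$, replace $u$ by an independent uniform point of $[L-1,L]$, and do the same with $u'$. The projections to $X$ are unchanged. The quantity $S_{\mathcal K_i}(\pi_i)$ does not decrease, by data processing and the monotonicity of $\kappa_i$.

Let $F$ be the density of $\nu_i$ and $\eta=\nu_i(u>L)$. The displaced mass has density at most a constant $C$, independent of $L$. By convexity, the new entropy is at most
\[\int_{u\leq L}\log F\,d\nu_i+\eta\log C-\eta\log\eta-(1-\eta)\log(1-\eta).\]
This tends to $H(\nu_i|\sigma\otimes\m_i)$ as $L\to\infty$. We may therefore assume that all $\nu_i,\nu_i'$ are carried by the compact space $Y=X\times[-\infty,L]$.

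For $\delta>0$, set
\[\kappa_i^\delta=\min(\kappa_i,1/\delta)+\delta,\qquad U=\sum_{j\geq1}U_j,\qquad U_j(u)=\delta e^{j(u-L)}/j!.\]
Apply the preceding paragraph with $\lambda_i=\lambda_i'=e^{-U}\sigma\otimes\m_i$. A vertex of class $i$ has $k$ half-edges of colour $i$ and $m_i$ half-edges of colour $*$. The kernels are $\mathcal K_i^\delta$, built from $\kappa_i^\delta$, and $\mathcal K_*$; they are continuous and positive on $Y^2$.

The given measures define a state, once $\pi_*$ is lifted to $Y^2$ by sampling $u$ given $x$ and $u'$ given $x'$ independently. This lift does not change $I(\pi_*)$. As $\delta\to0$, the lower limit of the value of $\B$ at this state is at least the left-hand side of \eqref{entropy}. It remains to bound $\max\B$.

\smallskip
\emph{A perturbation which lowers every $Z_\Gamma$.} Fix a class $i_0$, an integer $j\geq1$ and a smooth real function $\varphi$ on $X$ with $\int\varphi\,d\sigma=0$. Since the embedding is anticanonical, small charts have holomorphic lifts $\tilde x\in V\setminus\{0\}$ such that $d\sigma=e^{-\phi}|dz|^2$, where $\phi=\log|\tilde x|^2$. The function $\phi$ is strictly plurisubharmonic. If $C$ is large enough and
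\[\psi_t=(\Re t)\,\varphi+C(\Re t)^2,\]
then $\phi+\psi_t$ is plurisubharmonic in $(t,x)$ for small $|\Re t|$. At the left vertices of class $i_0$, replace $U_j(u)$ by $U_j(u+\psi_t(x))$. Denote the resulting objects by $Z_\Gamma(t)$ and $\B_t$. We claim that for all $\Gamma$ and all such $t$,
\begin{equation}\label{decrease}Z_\Gamma(t)\leq Z_\Gamma(0).\end{equation}

Each $\kappa_i^\delta$ is a positive mixture of indicator functions of half-lines $(-\infty,\ell]$, with $\ell\leq+\infty$. It is thus enough to prove \eqref{decrease} when every edge of colour other than $*$ carries such an indicator, with its own threshold.

Give the copies of $X$ at the right vertices the conjugate complex structure. The product of all the copies is a Fano manifold. On it, the local functions
\[w_{vv'}=\log\big(|\langle\tilde x_v,\tilde x_{v'}\rangle|^2+\eps|\tilde x_v|^2|\tilde x_{v'}|^2\big)=W_\eps(x_v,x_{v'})+\phi(x_v)+\phi(x_{v'})\]
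are plurisubharmonic. Substitute $u_v=\tilde u_v+\phi(x_v)$ at every vertex. At a vertex of class $i$, the measure $\m_i$, the $m_i$ edges of colour $*$ and the measure $\sigma$ produce the factor
\[e^{(k\theta_i+m_i\theta-1)\phi(x_v)}=1.\]
The edges of colour $*$ leave the factors $e^{-\theta w_{vv'}}$. The remaining factors have the forms
\begin{gather*}
e^{k\theta_i\tilde u_v},\qquad\mathbf 1\{\tilde u_v+\tilde u_{v'}+w_{vv'}\leq\ell\},\qquad\mathbf 1\{\tilde u_v+\phi(x_v)\leq L\},\\
e^{-U_{j'}(\tilde u_v+\phi(x_v))},\qquad e^{-U_j(\tilde u_v+\phi(x_v)+\psi_t(x_v))}.
\end{gather*}
Regard $w_{vv'}$, $\phi(x_v)$ and $\phi(x_v)+\psi_t(x_v)$ as independent real parameters. The product of these factors is jointly log-concave in the parameters and the $\tilde u_v$, and non-increasing in each parameter. By Pr\'ekopa's theorem, its integral in the $\tilde u_v$ is $e^{-\Phi}$, where $\Phi$ is a finite convex non-decreasing function of the parameters.

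A convex non-decreasing function of plurisubharmonic functions is plurisubharmonic. Berndtsson's theorem therefore shows that $\log Z_\Gamma(t)$ is concave for real $t$. Its derivative at $0$ is a linear combination of expectations of $\varphi(x_v)e^{ju_v}$. These vanish, because the integrand at $t=0$ is invariant under the diagonal action of $K$. This proves \eqref{decrease}.

\smallskip
\emph{Invariance of maximising states.} Lemma~\ref{bethe} and \eqref{decrease} give $\max\B_t\leq\max\B$. Evaluating $\B_t$ at a state which maximises $\B$, we obtain
\[\int e^{ju}\big(e^{j\psi_t(x)}-1\big)\,d\nu_{i_0}\geq0\]
for small real $t$ of either sign. Hence $\int\varphi(x)e^{ju}\,d\nu_{i_0}=0$ for every $j\geq1$ and every smooth $\varphi$ of mean zero. As $\nu_{i_0}$ has finite entropy, it gives no mass to $u=-\infty$. By polynomial approximation in $e^u$, it is the product of $\sigma$ with a measure in $u$. The same argument applies to every class, on both sides.

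For a maximising state we may thus write $\nu_i=\sigma\otimes F^{k'}\m_i$ and $\nu_i'=\sigma\otimes F'^{\,k'}\m_i$. Apply \eqref{gibbs} to $\pi_i$, with reference measure $\nu_i\otimes\nu_i'$ and the function $\mathcal K_i^\delta\,(FF')^{-k'/k}$. Together with $W_\eps\geq W$ and \eqref{radial}, this gives
\[S_{\mathcal K_i^\delta}(\pi_i)-\frac{H(\nu_i|\sigma\otimes\m_i)+H(\nu_i'|\sigma\otimes\m_i)}k\leq\log\Big(1+\delta\,\m_i\big((-\infty,L]\big)^{2/k}\Big).\]
Likewise $S_{\mathcal K_*}(\pi_*)\leq\log\iint\mathcal K_*\,d\sigma\,d\sigma\leq\log c(\theta)$. Since $U\geq0$, we conclude that $\max\B\leq\bar m\log c(\theta)+O(\delta)$. Letting $\delta\to0$ ends the proof.
\end{proof}

\section{The norm of the Knapp-Stein operators}\label{norm}

\subsection{Adjusting marginals}

The number $m_i$ depends on the class. For this reason, the marginals required of $\pi_*$ in Proposition~\ref{symm} will differ from those of the extremal pair we start with. The next lemma bounds the cost of this change.

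\begin{lemma}\label{adjust}
Let $(x,x')$ have law $\pi$. Suppose that for all bounded functions $a=a(x)$ and $b=b(x')$,
\begin{equation}\label{gap}|\mathrm{Cov}(a,b)|\leq\tfrac16(\mathrm{Var}\,a+\mathrm{Var}\,b).\end{equation}
Let $\chi(x)$ and $\chi'(x')$ have mean zero and modulus at most $1/3$. There is a probability measure $\pi_*$ whose marginals have densities $1+\chi$ and $1+\chi'$ with respect to those of $\pi$, and such that
\[H(\pi_*|\pi)\leq3\,(\E\chi^2+\E\chi'^2).\]
\end{lemma}

\begin{proof}
Let $\Phi(t)=\max_{|\xi|\leq1}(\xi t-\xi^2)$. It equals $t^2/4$ for $|t|\leq2$ and $|t|-1$ otherwise. The function $g=\mathrm{sign}\cdot\sqrt\Phi$ is odd, increasing, and concave on $\R_+$. Hence
\[(g(s)+g(t))^2\leq4\Phi\big(\tfrac{s+t}2\big)\leq2\Phi(s+t).\]
Given bounded $a(x)$ and $b(x')$, consider
\[J(a,b)=\E\big[a\chi+b\chi'-\Phi(a+b)\big].\]
Adding opposite constants to $a$ and $b$ does not change $J$, so we may assume that $\E g(a)=\E g(b)$. Then \eqref{gap} gives
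\[\E\Phi(a+b)\geq\tfrac12\E\big(g(a)+g(b)\big)^2\geq\tfrac13\big(\E\Phi(a)+\E\Phi(b)\big).\]
As $|3\chi|\leq1$, we have $a\chi-\Phi(a)/3\leq3\chi^2$, and similarly for $b$. Thus $J(a,b)\leq3(\E\chi^2+\E\chi'^2)$.

The set $\{|\xi|\leq1\}$ is convex and weakly compact in $L^2(\pi)$. By the minimax theorem,
\[\min_{|\xi|\leq1}\ \sup_{a,b}\ \E\big[\xi^2+a(\chi-\xi)+b(\chi'-\xi)\big]=\sup_{a,b}J(a,b).\]
A minimising $\xi$ must satisfy $\E[\xi|x]=\chi$, $\E[\xi|x']=\chi'$ and $\E\xi^2\leq3(\E\chi^2+\E\chi'^2)$. Take $\pi_*=(1+\xi)\pi$, for which $H(\pi_*|\pi)\leq\E\xi^2$.
\end{proof}

\subsection{The sharp inequality}

\begin{theorem}\label{criterion}
If $q$ is admissible for $X$, then
\[\|T_\theta f\|_q\leq c(\theta)\|f\|_p\qquad\text{for all }f\in L^p(X,\sigma).\]
Equality holds for the functions $\Pi_{1-\theta}(g)1$ with $g\in G$. In particular, \eqref{main} holds.
\end{theorem}

\begin{proof}
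The statement about equality follows from Lemma~\ref{cfunction} and the intertwining relation. Let $\Lambda$ be the norm, from $L^p$ to $L^q$, of the operator with kernel $e^{-\theta W_\eps}$. By monotone convergence, it suffices to prove that $\Lambda\leq c(\theta)$ for every $\eps>0$.

\smallskip
\emph{The extremal pair.} The kernel is continuous and positive, so the associated bilinear form attains its norm at non-negative unit vectors $f,f'\in L^p$. By the Euler-Lagrange equations, they are continuous and positive. Put
\[\mu=f^p,\qquad\mu'=f'^{\,p},\qquad w(x,x')=W_\eps(x,x')+\log\mu(x)+\log\mu'(x').\]
The same equations show that
\[\pi=\Lambda^{-1}e^{-\theta w}\,\mu\sigma\otimes\mu'\sigma\]
is a probability measure with marginals $\mu\sigma$ and $\mu'\sigma$. By definition of $\Lambda$, one has $\E[F(x)F'(x')]\leq\|F(x)\|_p\|F'(x')\|_p$ under $\pi$. Expanding to second order around $F=F'=1$ gives \eqref{gap}, since $p-1\leq1/3$.

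\smallskip
\emph{Cutting it into pieces.} Given $(x,x')$, choose $(i,s,s')$ with law
\[c(\theta)e^{\theta w}\,\omega_i\,\kappa_i(s+s'+w)F_i(s)F_i(s')\,d\m_i(s)\,d\m_i(s').\]
It has mass one by \eqref{unity}. Set $u=s+\log\mu(x)$ and $u'=s'+\log\mu'(x')$, so that
\[u+u'+W_\eps=s+s'+w.\]
Let $\tau_i$ be the probability of the label $i$, and $\pi_i$ the conditional law of $((x,u),(x',u'))$ given that label.

The hypotheses of Proposition~\ref{symm} hold. Indeed, $\log\mu$, $\log\mu'$ and $w$ are bounded, and so is $\tilde\kappa_i(t)=e^{\theta_it}\kappa_i(t)$. The density of $\pi_i$ with respect to $d\sigma\,d\sigma\,ds\,ds'$ is comparable to
\[\tilde\kappa_i(s+s'+w)\,\varrho_i(\gamma s)^{1/k'}\varrho_i(\gamma s')^{1/k'}.\]
It decays exponentially in $|s|+|s'|$, and $\tilde\kappa_i\log\tilde\kappa_i$ is bounded. All the entropies and logarithmic integrals below therefore converge absolutely.

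Let $\nu_i^0$ be the law of $(x,u)$ when $(x,s)$ has law $\mu\sigma\otimes r_i\m_i$. Define $\nu_i'^{\,0}$ in the same way, and let
\[E_i=H(\nu_i|\nu_i^0)+H(\nu_i'|\nu_i'^{\,0}).\]
Since $1-k\theta_i=m_i\theta$, the relevant densities are
\begin{gather*}
\frac{d\nu_i^0}{d(\sigma\otimes\m_i)}(x,u)=\mu(x)^{m_i\theta}\,r_i(s),\\
\frac{d\pi_i}{d(\nu_i^0\otimes\nu_i'^{\,0})}=\frac{c(\theta)\omega_i}{\Lambda\tau_i}\,\mathcal K_i\,\big(r_i(s)r_i(s')\big)^{-1/k}.
\end{gather*}
Inserting them in \eqref{chain}, the terms in $\log r_i$ cancel and we find
\begin{multline}\label{piece}
kS_{\mathcal K_i}(\pi_i)-H(\nu_i|\sigma\otimes\m_i)-H(\nu_i'|\sigma\otimes\m_i)\\
=k\log\frac{\Lambda\tau_i}{c(\theta)\omega_i}+(k-1)E_i-m_i\theta\int\log(\mu\mu')\,d\pi_i.
\end{multline}

\smallskip
\emph{The edges of colour $*$.} The left marginal required of $\pi_*$ is $(1+\chi)\mu\sigma$, where
\[\chi(x)=\frac{\E[m_i|x]}{\bar m}-1=\frac{\E[i|x]-\E i}{\bar m}.\]
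The right marginal is described by a similar function $\chi'$. By \eqref{bounds}, $\bar m\geq3N$, so both functions have modulus at most $1/3$. Pinsker's inequality, applied to the law of $i$ given $x$, and data processing give
\[\E\chi^2\leq\frac{N^2}{2\bar m^2}\sum_i\tau_iH\big(\text{law of $x$ given $i$}\,\big|\,\mu\sigma\big)\leq\frac{N^2}{2\bar m^2}\sum_i\tau_iH(\nu_i|\nu_i^0).\]
Lemma~\ref{adjust} thus provides $\pi_*$ with the required marginals and
\begin{equation}\label{cost}
\bar m\,H(\pi_*|\pi)\leq\frac{3N^2}{2\bar m}\sum_i\tau_iE_i\leq\frac N2\sum_i\tau_iE_i.
\end{equation}
By \eqref{chain}, $I(\pi_*)\leq H(\pi_*|\mu\sigma\otimes\mu'\sigma)$. Hence
\begin{equation}\label{filler}
S_{\mathcal K_*}(\pi_*)\geq\log\Lambda+\theta\int\log(\mu\mu')\,d\pi_*-H(\pi_*|\pi).
\end{equation}

\smallskip
\emph{Conclusion.} Insert \eqref{piece}, \eqref{cost} and \eqref{filler} in \eqref{entropy}. The integrals of $\log(\mu\mu')$ cancel, by the choice of the marginals of $\pi_*$. What remains is
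\[(k+\bar m)\log\frac{\Lambda}{c(\theta)}+k\sum_i\tau_i\log\frac{\tau_i}{\omega_i}+\Big(k-1-\frac N2\Big)\sum_i\tau_iE_i\leq0.\]
The second term is a multiple of a relative entropy of probability vectors, so it is non-negative. The third is non-negative by (A1). Therefore $\Lambda\leq c(\theta)$.
\end{proof}

\subsection{Explicit ranges of exponents}

Recall that $P$ is of \emph{Heisenberg type} if it is the stabiliser of the highest root line in the adjoint representation.

\begin{theorem}\label{ranges}
Let $G$ be a complex simple Lie group with Coxeter number $h$. Formula \eqref{main} holds
\begin{enumerate}
\item for every proper parabolic subgroup $P$ and every real $q\geq3h+13$;
\item for $P$ of Heisenberg type and every real $q\geq\iota+20$.
\end{enumerate}
\end{theorem}

\begin{proof}
We check that these exponents are admissible.

\textit{(1)} Take $k=h+4$ and $N=\lceil h/2\rceil+2$. The rank $r$ of $G$ satisfies $r\leq h-1$, and $n\leq rh/2$. We have $k\geq N+3$ and
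\[(k-1)(N-2)-N\geq\tfrac12h(h+2)-2\geq n,\qquad k+4N-1\leq3h+13.\]
This gives (A1) and (A2).

If $w_P$ is the longest element of the Weyl group of the Levi factor, then $2\rho_P=\rho+w_P\rho$. Coroots have height at most $h-1$. So a root of the nilradical whose coroot has height $t$ contributes a number $\beta\geq t/(t+h-1)$. There are at most $r$ positive coroots of each height. It follows that
\[\beta_j\geq\frac t{t+h-1},\qquad\text{where }t=\lceil j/r\rceil\leq\frac{h+1}2.\]
Since $q\geq3h$, we get $q\beta_j\geq3$ if $t=1$, and $q\beta_j\geq2t$ in general. In all cases $q\beta_j\geq t+2$. On the other hand $k+N+j-2\leq(t+2)(k-1)$, because $N\leq k-1$ and $j\leq tr$. This is (A3).

\textit{(2)} In type $C$, including $A_1$, the manifold $X$ is a projective space. Then $\iota=n+1$ and $\beta_j=j/\iota$. In the other types, $n=2\iota-1$ and $2\rho_P=\iota\tilde\alpha$, where $\tilde\alpha$ is the highest root.

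We claim that $\iota\beta_j\geq3$ for $j\geq18$. This is clear in type $C$, and empty in types $F_4$ and $G_2$, where $n\leq15$. In types $A$, $B$, $D$ and $E$, all but at most three roots of the nilradical satisfy $\langle\tilde\alpha,\alpha^\vee\rangle=1$. For those roots, $\iota\beta$ is the height of $\alpha^\vee$. The Dynkin diagram shows that at most four of these heights are less than $3$, which proves the claim.

Take $k=\iota+5$ and $N=4$. Conditions (A1) and (A2) are immediate, and (A3) reads $q(k-1)\beta_j\geq k+j+2$. For $j\leq17$, the left-hand side is at least $q(\iota+4)/\iota\geq q+4\geq k+19$. For $j\geq18$, it is at least $3(k-1)=k+2\iota+7$, while $j\leq2\iota-1$.
\end{proof}

\subsection{Perspectives}

Theorem~\ref{ranges} does not cover a bounded interval of exponents next to the first pole of $c$. Near that pole, the functions $\kappa_i$ defined by \eqref{deconv} need no longer be positive, and the symmetrisation does not apply to them. Nor have we considered the parameters beyond the pole, where $T_\theta$ is defined by analytic continuation. Those include the approach to the unitary axis at $q=2$, and a sharp inequality there would be a Hausdorff-Young theorem for the Fourier transforms attached to $G/P$. Finally, we have exhibited extremal functions but have not classified them.

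\end{document}
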